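\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathcal B}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\YY}{\mathcal Y}
\newcommand{\ra}{\rightarrow}
\newcommand{\iso}{\cong}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Def}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Presentations of Arbitrary Connected Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connected smooth orbifold is the quotient of a manifold
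by a locally free action of a unitary group. The orbifold may be noncompact
and noneffective, with stabilizers of unbounded order. The presentation can
be made equivariant for any action of a compact Lie group, which answers the
question of Henriques and Metzler on equivariant gerbes. More generally, a
connected proper Lie groupoid is equivalent to a compact group action if and
only if it has a representation on which its isotropy Lie algebras act
faithfully.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

An orbifold is \textit{presentable} if it is equivalent to the quotient of a
manifold by a compact Lie group. A presentation turns questions about the
orbifold into questions of equivariant topology, so one would like to know
when it exists. For an effective orbifold the frame bundle provides one.
Henriques and Metzler \cite{HM} took up the noneffective case. They presented
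a connected orbifold as the quotient of a finite abelian gerbe by a compact
group, and they presented such gerbes when no group acts. They closed by
asking whether a finite abelian gerbe with an action of a compact Lie group
$K$ always has a $K$-equivariant presentation.

The main advance since then is due to Pardon \cite{Pardon}, who proved that
a finite-dimensional orbifold is presentable provided that \textit{the orders
of all its stabilizers are bounded}. This covers every compact orbifold, and
his theorem applies to topological orbispaces as well. Becerra and Lupercio
\cite{BL1}, \cite{BL2} have given another proof, with explicit ranks, under
the same hypothesis. Quotients by discrete groups had been treated by L\"uck
and Oliver \cite{LO}.

All of these results produce a vector bundle whose fibers are multiples of
the regular representations of the stabilizers. No such bundle exists when
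the stabilizers have unbounded order, as already happens for a plane with one
cone point of each order. Nor does one exist when some stabilizer has
positive dimension, as in the equivariant question when $K$ does not act
locally freely. In this paper we settle both cases.

\begin{itemize}
\item \textit{Every connected orbifold is presentable}
(Cor.~\ref{cor:connected}). The group can be taken to be $U(r)$, where $r$
depends only on the dimension and on the order of the generic stabilizer.
\item \textit{The equivariant question of \cite{HM} has a positive answer}
(Cor.~\ref{cor:question}). The action of $K$ is arbitrary, and it may have
infinitely many orbit types.
\item \textit{A connected proper Lie groupoid is presentable if and only if it
has a representation on which each stabilizer acts with finite kernel}
(Thm.~\ref{thm:groupoids}).
\end{itemize}

We also obtain an equivariant form of Serre's theorem on the Brauer group
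(Cor.~\ref{cor:serre}). For compact group actions on manifolds, this gives the
twisted vector bundles whose existence was conjectured by Tu, Xu and
Laurent-Gengoux \cite[\S5]{TXL}. Examples at the end of the paper show that
neither connectedness nor smoothness can simply be omitted. Our proof does
not give an explicit value for $r$.

\subsection{Outline of the Argument}

Pardon's theorem is an ingredient of the proof. We use it only for compact
orbispaces, and we reach that case in three steps.

In Section~\ref{sec:stab} we enlarge each stabilizer $G$ to a compact Lie
group $G^{*}$ taken from a finite list. For instance, a long cyclic group of
rotations is enlarged to a circle. The enlargement respects the inclusions
between stabilizers of nearby points, and this is where smoothness enters.

In Section~\ref{sec:compact} we solve the problem for compact stacks whose
stabilizers may have positive dimension. We pass to a flag bundle and then
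extract roots of sections of line bundles. The resulting stack maps to a
compact orbispace without losing the finite groups that we need to detect. We
pull back Pardon's bundle and push it down again.

In Section~\ref{sec:gerbes} we combine the two steps, mapping an equivariant
gerbe, one skeleton at a time, to a compact universal example. The
presentation theorems follow in Section~\ref{sec:pres}.

Several of the tools are adapted from elsewhere. Pushing a bundle forward
along a cover is a standard device in the algebraic version of the problem;
see \cite{EHKV}. Lemma~\ref{lem:root} is a topological version of the passage
from bundles on root stacks \cite{Cadman} to parabolic bundles \cite{Borne}.
Lemma~\ref{lem:flag} is a form of Berezin--Toeplitz quantization \cite{BMS}.
A compact universal example is also used to get uniform bounds in
\cite{Pardon}.

\section{Groupoids and Stacks}
\label{sec:groupoids}

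We follow the conventions of \cite{HM}, and cite that paper by the numbering
of its arXiv version. Manifolds are Hausdorff, second countable, and of
constant dimension. An \textit{orbifold} is a smooth proper \'etale groupoid,
up to equivalence. The \textit{ineffective stabilizer} of a point consists of
the stabilizer arrows that induce the identity germ. These groups form a
local system \cite[Prop.~2.4]{HM}, so on a connected orbifold they all have
the same order. An orbifold is \textit{purely ineffective} if all of its
stabilizer arrows are ineffective. It is then a gerbe over its coarse
quotient, which is a manifold \cite[Prop.~4.2]{HM}.

We identify a groupoid with its stack $X$. We write $|X|$ for the coarse
quotient, $G_{x}$ for the stabilizer of a point $x$, $[Y/G]$ for a quotient
stack, and $\BB G=[\ast/G]$. We call $X$ connected if $|X|$ is. The identity
component of a Lie group $G$ is $G^{0}$.

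\subsection{Charts and Bundles}

A \textit{chart} of $X$ is an open substack $[Y/G]$ with $G$ a compact Lie
group and $Y$ locally compact and metrizable. It is \textit{centered} at $x$
if $x$ comes from a fixed point of $G$, so that $G=G_{x}$. By the slice
theorem, a stack covered by charts has arbitrarily small charts centered at
each point. A proper smooth groupoid has centered charts in which $Y$ is a
ball in a representation; this is the linearization theorem \cite{CS}.

Vector bundles are complex, Hermitian and of finite rank, unless we say
otherwise. On a small enough chart centered at $x$, a bundle $E$ is
\textit{constant}: it is isomorphic to $Y\times E_{x}$ with the diagonal
action.

\begin{Def}
A bundle $E$ on $X$ is \textbf{faithful} if each $G_{x}$ acts faithfully on
$E_{x}$. It is \textbf{almost faithful} if each $G_{x}$ acts with finite
kernel, that is, if its Lie algebra acts faithfully.
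\end{Def}

If $E$ is faithful of rank $r$, its bundle $P$ of unitary frames has no
stabilizers. Locally $P$ is the quotient of $Y\times U(r)$ by a free action of
$G$, and $X\iso[P/U(r)]$. If $X$ and $E$ are smooth then $P$ is a manifold
(see \cite{Kalisnik}, \cite{Trentinaglia}). The next lemma lets us work with
continuous bundles until the end.

\begin{lemma}\label{lem:smooth}
A continuous vector bundle $E$ on a proper smooth groupoid is isomorphic to a
smooth one.
\end{lemma}
\begin{proof}
Choose a locally finite cover by charts $U_{a}$ on which $E$ is isomorphic to
a constant bundle $E_{a}$. Let $g_{ab}:E_{b}\ra E_{a}$ be the unitary
transition maps. Choose smooth real functions $\beta_{a}$ supported in $U_{a}$
with $\sum\beta_{a}^{2}=1$. The matrix $p=(\beta_{a}\beta_{b}g_{ab})$ is an
orthogonal projection with image isomorphic to $E$.

By local approximation, averaging and a partition of unity, there are smooth
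bundle maps $g'_{ab}$ within $1/10$ of $g_{ab}$, with
$g'_{ba}=(g'_{ab})^{*}$. Then $p'=(\beta_{a}\beta_{b}g'_{ab})$ is self-adjoint
and $\|p'-p\|\le1/10$. Near a point $x$, both matrices act on the sum of the
finitely many $E_{a}$ with $x\in\operatorname{supp}\beta_{a}$. The sum of the
eigenspaces of $p'$ with eigenvalues greater than $1/2$ is therefore a smooth
bundle, and $p$ maps it isomorphically onto the image of $p$.
\end{proof}

\subsection{Group Actions}

Let $K$ be a compact Lie group. By a \textit{$K$-orbifold} we mean an orbifold
$\OO$ given as the total space of a principal $K$-bundle over a proper smooth
groupoid, which we denote $[\OO/K]$. A strict action of $K$ on an orbifold
groupoid $\GG$, as in \cite{HM}, is an example, with quotient $\GG\rtimes K$.
The real tangent bundle of $\OO$ descends to $[\OO/K]$.

\section{Stabilizers}
\label{sec:stab}

We begin with an elementary fact which will be used twice.

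\begin{lemma}\label{lem:power}
Let $\Gamma$ be a group with a normal subgroup $F$ of order at most $m$ such
that $\Gamma/F$ is abelian, and let $q=(m!)^{3}$. Then
$\gamma\mapsto\gamma^{q}$ is a homomorphism from $\Gamma$ to its center, and
it is trivial on $F$.
\end{lemma}
\begin{proof}
The orders of $F$ and $\Aut(F)$ divide $m!$, so $\gamma^{m!}$ centralizes $F$.
For $\delta\in\Gamma$ we have $\delta\gamma^{m!}\delta^{-1}=\gamma^{m!}f$ with
$f\in F$. Raising this to the power $m!$ shows that $\gamma^{u}$ is central,
where $u=(m!)^{2}$. Next, $(\gamma\delta)^{u}=\gamma^{u}\delta^{u}f'$ for some
$f'\in F$. Raising this to the power $m!$ gives
$(\gamma\delta)^{q}=\gamma^{q}\delta^{q}$.
\end{proof}

\subsection{Subgroups of the Unitary Group}

We use two classical theorems about a compact Lie group $Q$. Jordan's theorem
says that the finite subgroups of $Q$ have abelian subgroups of bounded index.
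The theorem of Montgomery and Zippin \cite{MZ} says that a closed subgroup $H$
has a neighborhood such that every subgroup contained in it is conjugate to a
subgroup of $H$.

\begin{lemma}\label{lem:list}
There are finitely many closed subgroups $N_{i}\subset U(n)$ such that every
closed subgroup of $U(n)$ is conjugate to a group $G$ with
$[N_{i}^{0},N_{i}^{0}]\subset G\subset N_{i}$ for some $i$.
\end{lemma}
\begin{proof}
There are finitely many conjugacy classes of connected semisimple subgroups
of $U(n)$. We may therefore fix one such subgroup $S$ and consider only groups
with $[G^{0},G^{0}]=S$. Let $Q$ be the normalizer of $S$ modulo $S$. Then
$G/S$ belongs to the set $\mathcal A$ of closed subgroups of $Q$ with abelian
identity component.

Any $H\in\mathcal A$ can be written as $\Phi H^{0}$ with $\Phi$ finite, since
the class of the extension $H$ of $\pi_{0}H$ by the torus $H^{0}$ is torsion.
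So $H$ is the limit, in the Hausdorff metric, of the finite groups generated
by $\Phi$ and the $k$-torsion of $H^{0}$. Having an abelian subgroup of index
at most $j$ is a closed condition in the compact space of closed subgroups of
$Q$. If $j$ is the Jordan constant of $Q$, it follows that $\mathcal A$ is
exactly the set defined by this condition. Hence $\mathcal A$ is compact.

By the Montgomery--Zippin theorem, there are finitely many members of
$\mathcal A$ such that every member is conjugate into one of them. Their
preimages $N_{i}$ in $U(n)$ satisfy $[N_{i}^{0},N_{i}^{0}]\subset S$.
\end{proof}

Every closed subgroup of $U(n)$ is the stabilizer of a vector in some
representation \cite{Palais}. Fix a representation $W$ which contains $\C^{n}$
and in which each $N_{i}$ is such a stabilizer. For a closed subgroup
$G\subset U(n)$, let $G^{\natural}\supset G$ be the group of elements of
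$U(n)$ that fix every vector of $W^{G}$, and put $C_{G}=(G^{\natural})^{0}$.
This construction commutes with conjugation, and $G$ normalizes $C_{G}$.

\begin{lemma}\label{lem:hull}
The groups $C_{G}$ have the following properties.
\begin{enumerate}
\item If $H\subset G$ then $C_{H}\subset C_{G}$.
\item Every vector of $\C^{n}$ fixed by $G$ is fixed by $C_{G}$.
\item $[C_{G},C_{G}]\subset G$, so that $C_{G}/(C_{G}\cap G)$ is a torus.
\item The groups $C_{G}G$ fall into finitely many conjugacy classes.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two statements are immediate. For the third, we may assume that
$[N_{i}^{0},N_{i}^{0}]\subset G\subset N_{i}$. Then $N_{i}$ is the stabilizer
of a vector of $W^{G}$, so $C_{G}\subset N_{i}^{0}$. Finally, $G^{\natural}$
is the stabilizer of a vector in the fixed representation $W^{\oplus\dim W}$,
which has finitely many orbit types, and $C_{G}G$ is a union of components of
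$G^{\natural}$.
\end{proof}

\subsection{Enlarging a Stabilizer}

The stabilizers we meet will be finite extensions of subgroups of $U(n)$. Such
an extension of $G$ need not extend over $C_{G}G$. It does embed in an
extension of $C_{G}G$ with a larger, but still bounded, kernel.

\begin{proposition}\label{prop:star}
Fix $n$ and $m$. To each compact Lie group $G$ with a representation
$\rho:G\ra U(n)$ whose kernel has order at most $m$, one can associate a
compact Lie group $G^{*}\supset G$ and an extension $\rho^{*}:G^{*}\ra U(n)$
of $\rho$ with finite kernel, such that:
\begin{enumerate}
\item $G^{*}$ is generated by $G$ and $(G^{*})^{0}$;
\item the pairs $(G^{*},\rho^{*})$ fall into finitely many isomorphism
classes;
\item if $H\subset G$ is the stabilizer of a vector of $\C^{n}$, then the
inclusion of $H$ extends to an injective homomorphism $H^{*}\ra G^{*}$
compatible with the maps to $U(n)$.
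\end{enumerate}
\end{proposition}

Here an isomorphism of pairs is allowed to conjugate the representation. The
construction is natural for such isomorphisms, so it applies to
representations on any Hermitian space of dimension $n$.

\begin{proof}
Let $F=\ker\rho$ and $C=C_{\rho(G)}$. Let $\tilde C\ra C$, $c\mapsto\bar c$,
be the universal cover. The conjugation action of $G$ on $C$ lifts to
$\tilde C$, and we have a surjective homomorphism
\[
  \tilde C\rtimes G\ra C\rho(G),\qquad(c,g)\mapsto\bar c\,\rho(g).
\]
Let $\Delta$ be its kernel, and let $\Gamma=\pi_{0}\Delta$.

We first compute $\Gamma$. Let $D\subset\tilde C$ be the preimage of
$C\cap\rho(G)$. If $(c,g)\in\Delta$, then $g$ acts on $\tilde C$ as
conjugation by $c^{-1}$. It follows that $(c,g)\mapsto c^{-1}$ is a
homomorphism $\Delta\ra D$; it is onto, with kernel $F$. Write
$\tilde C=S\times\R^{a}$ with $S$ semisimple and simply connected. By
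Lemma~\ref{lem:hull}(3), $D$ is the product of $S$ and a closed subgroup of
$\R^{a}$. So $D^{0}$ is simply connected, and $\Delta^{0}\ra D^{0}$ is an
isomorphism. This gives an exact sequence
\[
  1\ra F\ra\Gamma\ra\Lambda\ra1,\qquad
  \Lambda=\pi_{0}D=\pi_{1}\bigl(C/(C\cap\rho(G))\bigr),
\]
in which $\Lambda$ is free abelian of rank at most $n$.

Let $q=(m!)^{3}$. By Lemma~\ref{lem:power}, the $q$th powers form a
characteristic subgroup $\Gamma^{q}$. If $\gamma^{q}\in F$, then $\gamma\in F$
because $\Lambda$ has no torsion, and so $\gamma^{q}=1$. Hence the sequence
\begin{equation}\label{eq:kernel}
  1\ra F\ra\Gamma/\Gamma^{q}\ra\Lambda/q\Lambda\ra1
\end{equation}
is exact. The preimage $\Delta_{q}\subset\Delta$ of $\Gamma^{q}$ is a closed
normal subgroup of $\tilde C\rtimes G$. We define
\[
  G^{*}=(\tilde C\rtimes G)/\Delta_{q}.
\]
This group maps onto $C\rho(G)$ with kernel $\Gamma/\Gamma^{q}$, of order at
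most $mq^{n}$, so it is compact. Since $G\cap\Delta=F$, the sequence
\eqref{eq:kernel} shows that $G$ embeds in $G^{*}$. Statement (1) holds
because $\tilde C$ is connected.

A compact Lie group has only finitely many extensions by finite groups of
bounded order. Indeed, it has finitely many covering spaces of bounded degree,
and on each of them its multiplication has finitely many continuous lifts.
Together with Lemma~\ref{lem:hull}(4), this proves (2).

Now let $H$ be the stabilizer of $v\in\C^{n}$, so that $F\subset H$. We use
the subscript $H$ for the objects constructed from $H$. The inclusion
$C_{H}\subset C$ induces $\tilde C_{H}\rtimes H\ra\tilde C\rtimes G$, and
hence a homomorphism $H^{*}\ra G^{*}$ over $U(n)$. Since $C_{H}$ fixes $v$, we
have $C_{H}\cap\rho(G)=C_{H}\cap\rho(H)$. So the homomorphism of tori
\[
  C_{H}/(C_{H}\cap\rho(H))\ra C/(C\cap\rho(G))
\]
is injective. The fundamental group of a subtorus is a direct summand, so
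$\Lambda_{H}/q\Lambda_{H}\ra\Lambda/q\Lambda$ is injective. By
\eqref{eq:kernel}, the map $H^{*}\ra G^{*}$ is injective on the kernel of
$H^{*}\ra U(n)$, and therefore it is injective.
\end{proof}

\section{Compact Stacks}
\label{sec:compact}

\begin{Def}
A \textbf{compact stack} is a topological stack with compact Hausdorff coarse
quotient, covered by charts $[Y/G]$ in which $Y$ is separable and of finite
covering dimension.
\end{Def}

Passing to the orbit space of a compact Lie group does not raise the dimension
of a separable metric space \cite[\S1.7]{Palais}. So the coarse quotient of a
compact stack is metrizable and finite-dimensional. The frame bundles, flag
bundles, root stacks and mapping cones that we form below are again compact
stacks, as one sees from their charts.

\begin{theorem}\label{thm:compact}
Let $\UU$ be a compact stack with an almost faithful bundle $V$ of rank $n$.
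Suppose that the images of the stabilizers in $U(n)$ fall into finitely many
conjugacy classes. Then $\UU$ has a faithful bundle of constant rank.
\end{theorem}

Throughout this section, $F_{x}$ denotes the kernel of the action of $G_{x}$
on $V_{x}$. On a chart centered at $x$ over which $V$ is constant, all these
kernels are subgroups of $F_{x}$. By compactness their orders are bounded, say
by $m$. Our task is to find a bundle on which every $F_{x}$ acts faithfully.
We prove four preliminary results before proving the theorem.

\subsection{Finite Quotients}

We need the following case of \cite[Thm.~1.1]{Pardon}. Let $Z$ be a
topological stack with proper diagonal and compact coarse quotient, covered by
open substacks which are quotients of spaces by finite groups. Then $Z$ has a
vector bundle whose fibers are nonzero multiples of the regular
representations of the stabilizers.

\begin{lemma}\label{lem:finite}
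Let $\YY$ be a compact stack with a normal subgroup $A_{y}\subset G_{y}$ given
at each point, compatibly with isomorphisms of points. Suppose that $\YY$ is
covered by charts $[Y/G]$, each having a closed normal subgroup $A\subset G$
of finite index such that $A_{y}=A\cap G_{y}$ for all $y\in Y$. Then $\YY$ has
a vector bundle on which each $G_{y}$ acts with kernel $A_{y}$.
\end{lemma}
\begin{proof}
Take a finite cover by such charts $[Y_{a}/G_{a}]$, with subgroups $A_{a}$.
Let $\YY_{0}=\coprod[Y_{a}/A_{a}]$, and let $\YY_{p}$ be the $(p+1)$-fold
fiber product of $\YY_{0}$ over $\YY$. Each $[Y_{a}/A_{a}]$ is a finite
covering of an open substack of $\YY$, and any point of $\YY_{p}$ over $y$ has
stabilizer $A_{y}$. So each face map $\YY_{p+1}\ra\YY_{p}$ is, on each piece
of its source, a finite covering of an open substack, and the stabilizers act
trivially on its fibers. Such a covering is trivial on small centered charts,
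so it is pulled back from a covering of coarse quotients.

It follows that $Z_{p}=|\YY_{p}|$ is the nerve of an \'etale groupoid $Z$, and
that there is a map $\YY\ra Z$ which is given in charts by
\[
  [Y_{a}/G_{a}]\ra[(Y_{a}/A_{a})/(G_{a}/A_{a})].
\]
On stabilizers it is the quotient map $G_{y}\ra G_{y}/A_{y}$. We have
$|Z|=|\YY|$. The map $Z_{1}\ra Z_{0}\times_{|Z|}Z_{0}$ is proper, because the
source map of $Z$ is a finite covering over each overlap of two charts. Since
$|Z|$ is Hausdorff, $Z_{0}\times_{|Z|}Z_{0}$ is closed in $Z_{0}\times Z_{0}$.
So $Z$ has proper diagonal. Now pull back the bundle given by Pardon's
theorem.
\end{proof}

\subsection{Roots}

Let $\xi$ be a line bundle on a compact stack $\UU$, let $z$ be a section, and
let $q\ge1$. The \textit{root stack} $\UU'\ra\UU$ classifies a $q$th root of
$\xi$ together with a section $w$ of it satisfying $w^{q}=z$. Over a chart
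$[Y/G]$ on which $\xi$ is given by a character $\mu$, it is $[Y'/G']$, where
\begin{equation}\label{eq:root}
\begin{aligned}
  Y'&=\{(y,w)\in Y\times\C \mid w^{q}=z(y)\},\\
  G'&=\{(g,t)\in G\times U(1)\mid t^{q}=\mu(g)\},
\end{aligned}
\end{equation}
and $(g,t)(y,w)=(gy,tw)$. The map $\UU'\ra\UU$ is an isomorphism where
$z\neq0$. If $x'$ lies over $x$, the subgroup of $G_{x}$ acting trivially on
$\xi_{x}$ lifts canonically to $G_{x'}$ by $g\mapsto(g,1)$.

\begin{lemma}\label{lem:root}
For each bundle $E$ on $\UU'$ there is a bundle $E^{\flat}$ on $\UU$ such
that, for every $x'$ over $x$, the fibers $E_{x'}$ and $E^{\flat}_{x}$ are
isomorphic as representations of this subgroup.
\end{lemma}
\begin{proof}
Where $z\ne0$, put $E^{\flat}=E$. Near a zero of $z$, take a centered chart
\eqref{eq:root} on which $E$ is constant. Its fiber decomposes as
$\bigoplus_{j=0}^{q-1}E_{j}$, where the central elements $(1,\zeta)$ with
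$\zeta^{q}=1$ act on $E_{j}$ by $\zeta^{j}$. Multiplying the action on $E_{j}$
by the character $t^{-j}$ gives a representation of $G$. Define $E^{\flat}$ on
$[Y/G]$ to be the corresponding constant bundle. Where $w\neq0$, identify it
with $E$ by the equivariant isometry $\bigoplus_{j}(w/|w|)^{j}$.

We check that two such definitions agree near a common zero of $z$. The
transition function of $E$ has blocks $a_{jl}$ satisfying
$a_{jl}(y,\zeta w)=\zeta^{j-l}a_{jl}(y,w)$. In particular the off-diagonal
blocks vanish where $w=0$. Hence the matrix with blocks
$(w/|w|)^{l-j}a_{jl}$ extends continuously to $w=0$, by the value $a$ there.
It is invariant under $w\mapsto\zeta w$, so it is a continuous function of
$y$. These matrices are unitary and equivariant, and they satisfy the cocycle
condition both where $w\neq0$ and where $w=0$. They therefore define
$E^{\flat}$. The last assertion holds because $t=1$ on the subgroup in
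question.
\end{proof}

\begin{proposition}\label{prop:toral}
Let $\UU$ be a compact stack with an almost faithful bundle $V$ which is a sum
of $n$ line bundles. Suppose that only finitely many subgroups of
$T=U(1)^{n}$ occur as images of stabilizers. Then $\UU$ has a bundle on which
every $F_{x}$ acts faithfully.
\end{proposition}
\begin{proof}
Write $\lambda:G_{x}\ra T$ for the action on $V_{x}$. Choose a finite set
$\mathcal X$ of characters of $T$, containing the coordinate characters, such
that each $\lambda(G_{x})$ is the intersection of the kernels of some members
of $\mathcal X$.

Each $\chi\in\mathcal X$ determines a line bundle $\xi_{\chi}$. The set of
points whose stabilizers act trivially on $\xi_{\chi}$ is an open subset
$U_{\chi}\subset|\UU|$. Over it, $\xi_{\chi}$ descends to a line bundle on a
finite-dimensional metric space, and so it is generated by finitely many
sections, which we may take to be bounded. Multiply them by a continuous
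function that vanishes exactly off $U_{\chi}$, and extend by zero. We take at
least one section for each $\chi$, using zero if $U_{\chi}$ is empty.

List all of these sections as $z_{1},\dots,z_{s}$, with corresponding
characters $\chi_{1},\dots,\chi_{s}$, and put $\mu_{i}=\chi_{i}\lambda$. The
homomorphism $\mu=(\mu_{1},\dots,\mu_{s})$ has the same kernel as $\lambda$.
By construction, for every point $y$,
\begin{equation}\label{eq:cut}
  \lambda(G_{y})=\{\tau\in T\mid\chi_{i}(\tau)=1
  \text{ whenever }z_{i}(y)\ne0\}.
\end{equation}

Let $q=(m!)^{3}$, and let $\YY$ be obtained from $\UU$ by taking $q$th roots
of $z_{1},\dots,z_{s}$ in turn. Over a centered chart $[Y/G]$ on which $V$ is
constant, $\YY$ is given by \eqref{eq:root}, now with $w\in\C^{s}$ and
$t\in U(1)^{s}$. The kernel $F$ of $\lambda:G\ra T$ has order at most $m$, so
Lemma~\ref{lem:power} applies to $G$. Thus
\[
  A=\{(g^{q},\mu(g))\mid g\in G\}
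\]
is a closed central subgroup of $G'$. It has the same dimension as $G'$, and
hence finite index. For $y'=(y,w)$ define
\[
  A_{y'}=\{(g^{q},\mu(g))\mid g\in G_{y}\}.
\]
If $g\in G_{y}$, then $\mu_{i}(g)=1$ whenever $w_{i}\neq0$. So $A_{y'}$ lies
in the stabilizer $G'_{y'}$. Its definition does not depend on the chart.

We claim that $A_{y'}=A\cap G'_{y'}$. Suppose that $(g^{q},\mu(g))$ fixes
$y'$. Then $\mu_{i}(g)=1$ whenever $z_{i}(y)\ne0$. By \eqref{eq:cut}, we have
$g=hf$ with $h\in G_{y}$ and $f\in F$. Therefore
$(g^{q},\mu(g))=(h^{q},\mu(h))\in A_{y'}$, as claimed.

By Lemma~\ref{lem:finite}, $\YY$ has a bundle on which the stabilizers act
with kernels $A_{y'}$. If $\mu(g)=1$ then $g\in F$ and $g^{q}=1$. So $A_{y'}$
meets $F_{y}\times\{1\}$ trivially, and $F_{y}$ acts faithfully on this
bundle. Since $F_{y}$ acts trivially on each $\xi_{\chi}$, we can apply
Lemma~\ref{lem:root} $s$ times to finish the proof.
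\end{proof}

\subsection{Flags}

Let $V$ be an almost faithful bundle of rank $n$ on a compact stack $\UU$, and
let $\FF\ra\UU$ be its bundle of complete flags. The group $F_{x}$ acts
trivially on the fiber $\FF_{x}$.

\begin{lemma}\label{lem:flag}
Suppose that $\FF$ has a bundle $E$ such that $F_{x}$ acts faithfully on
$E_{y}$ for all $x$ and all $y\in\FF_{x}$. Then $\UU$ has a bundle on which
every $F_{x}$ acts faithfully.
\end{lemma}
\begin{proof}
We will construct a finite rank operator on each fiber which is nearly a
projection, and take its spectral subspace.

Let $\nu=n(n-1)/2$. Let $\Sigma_{k}$ be the irreducible representation of
$U(V_{x})$ with highest weight $k(n-1,\dots,1,0)$. By Weyl's formula its
dimension is $d_{k}=(k+1)^{\nu}$. A flag $y$ determines a highest weight line
$\ell_{y}\subset\Sigma_{1}$, distinct flags give distinct lines, and
$\ell_{y}^{\otimes k}\subset\Sigma_{k}\subset\Sigma_{1}^{\otimes k}$. Let
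$B(y,y')$ be $d_{k}$ times the orthogonal projection
$\ell_{y'}^{\otimes k}\ra\ell_{y}^{\otimes k}$. Then
$|B(y,y')|=d_{k}c(y,y')^{k}$, where $c$ is continuous, independent of $k$, and
less than $1$ off the diagonal.

Give $\FF_{x}$ its invariant probability measure. By Schur orthogonality, $B$
is the integral kernel of an orthogonal projection $\Pi$ of rank $d_{k}$ on
$L^{2}(\FF_{x};\ell^{\otimes k})$, and $\int c(y,u)^{2j}\,du=1/d_{j}$. Taking
$k$ even from now on, we get
\begin{equation}\label{eq:B}
  \int|B(y,u)|^{2}\,du=d_{k},\qquad
  \int|B(y,u)|\,du=\frac{d_{k}}{d_{k/2}}\le2^{\nu}.
\end{equation}

An equivariant bundle on a compact space embeds in a constant one
\cite[Prop.~2.4]{Segal}. So we can cover $\UU$ by finitely many charts
$[Y_{a}/G_{a}]$ such that, over each, $E$ has an isometric equivariant
embedding $\iota_{a}$ in the constant bundle given by a representation of
$G_{a}$. Let $\beta_{a}$ be a subordinate partition of unity on $|\UU|$. For
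$y,y'\in\FF_{x}$ put
\[
  \theta(y,y')=\sum_{a}\beta_{a}(x)\,\iota_{a}(y)^{*}\iota_{a}(y')
  :E_{y'}\ra E_{y}.
\]
This is a continuous bundle map on the compact stack $\FF\times_{\UU}\FF$,
with $\|\theta\|\le1$ and $\theta(y,y)=1$. Let $P_{x}$ be the operator on
$L^{2}(\FF_{x};\ell^{\otimes k}\otimes E)$ with kernel $B\otimes\theta$. Since
$P_{x}=\sum\beta_{a}(x)\iota_{a}^{*}(\Pi\otimes1)\iota_{a}$, it has finite
rank and satisfies $0\le P_{x}\le1$.

The kernel of $P_{x}^{2}-P_{x}$ is
\[
  \int B(y,u)B(u,y')\otimes
  \bigl(\theta(y,u)\theta(u,y')-\theta(y,y')\bigr)\,du.
\]
The last factor has norm at most $2$ and vanishes when $u=y$. By compactness,
for each $\epsilon>0$ there is a $\delta>0$, independent of $x$, such that its
norm is at most $\epsilon$ when $c(y,u)>1-\delta$. By \eqref{eq:B}, the
integral of the norm of the kernel in either variable is then at most
\[
  2^{\nu}\bigl(2^{\nu}\epsilon+2d_{k}(1-\delta)^{k}\bigr).
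\]
By Schur's test this also bounds $\|P_{x}^{2}-P_{x}\|$. Hence for large $k$ no
$P_{x}$ has $1/2$ in its spectrum.

Let $\hat E_{x}$ be the sum of the eigenspaces of $P_{x}$ with eigenvalues
greater than $1/2$. Locally on the space $Y$ of a chart, forgetting the group
action, $V$ is trivial and $E$ is isometric to the pullback of a bundle on the
flag manifold. In such a trivialization $P_{x}$ is norm continuous in $x$. So
the $\hat E_{x}$ form a vector bundle on $Y$. The definition of $P_{x}$ is
intrinsic, so these bundles are equivariant and glue to a bundle $\hat E$ on
$\UU$.

Finally let $1\neq f\in F_{x}$. Let $E'\subset E|_{\FF_{x}}$ be the orthogonal
complement of the subbundle fixed by $f$; it has rank $e>0$. Since $\theta$
commutes with $f$, the operator $P_{x}$ restricts to an operator $P'$ on
sections of $\ell^{\otimes k}\otimes E'$. We have $\tr P'=ed_{k}$, and
\[
  \tr P'^{2}=\iint|B(y,u)|^{2}\,\|\theta(y,u)|_{E'}\|_{HS}^{2}\,du\,dy
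  =(1+o(1))\,ed_{k}.
\]
The last equality holds uniformly in $x$ and $f$, because $|B|^{2}/d_{k}$ is a
probability density that concentrates on the diagonal, where $\theta=1$. As
$P'\ge0$, we get $\|P'\|\ge\tr P'^{2}/\tr P'>1/2$ for all large $k$. So
$\hat E_{x}$ contains a nonzero section of $\ell^{\otimes k}\otimes E'$. Since
$f$ acts trivially on $\ell$, it does not fix this section.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
On $\FF$ the bundle $V$ splits into line bundles, and the kernels of the
stabilizers are still the groups $F_{x}$. If $H\subset U(n)$ is the image of
$G_{x}$, then the images in $T$ of the stabilizers of points of $\FF_{x}$ are
the isotropy groups of $T$ acting on the compact manifold $U(n)/H$. There are
finitely many of these for each conjugacy class of $H$. So
Proposition~\ref{prop:toral} applies to $\FF$, and Lemma~\ref{lem:flag} gives
a bundle $\hat E$ on $\UU$ on which every $F_{x}$ acts faithfully. Then
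$V\oplus\hat E$ is faithful. Its rank takes finitely many values, and we make
it constant by adding trivial bundles over open and closed substacks.
\end{proof}

\section{Equivariant Gerbes}
\label{sec:gerbes}

\begin{theorem}\label{thm:gerbe}
Given a compact Lie group $K$ and integers $d,m$, there is an integer $r$ with
the following property. If $\OO$ is a purely ineffective $K$-orbifold of
dimension $d$ whose stabilizers have order at most $m$, then $X=[\OO/K]$ has a
faithful bundle of rank $r$.
\end{theorem}

We fix some notation for the proof. The coarse quotient $M=|\OO|$ is a smooth
$K$-manifold, and $X\ra[M/K]$ is a gerbe. In a small centered chart this map
is $[Y/G]\ra[Y/(G/F)]$, where $Y$ is a slice in $M$ and $F$, the kernel of
$G\ra K$, is a stabilizer of $\OO$.

Choose an invariant Riemannian metric on $M$ and a faithful unitary
representation of $K$. Let $V$ be the pullback to $X$ of the sum of this
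representation and $TM\otimes\C$. Its rank $n$ depends only on $K$ and $d$.
Each $G_{x}$ acts on $V_{x}$ with kernel of order at most $m$, so
Proposition~\ref{prop:star} provides a group $G_{x}^{*}$ acting on $V_{x}$.

\subsection{Cells}

By Illman's theorem \cite{Illman}, $M$ is a locally finite $K$-CW complex of
dimension at most $d$. Let $X^{k}\subset X$ be the part lying over the
$k$-skeleton.

\begin{lemma}\label{lem:cell}
The pullback of $X$ to a closed cell $[(K/H\times D^{k})/K]=D^{k}\times\BB H$
is isomorphic to $D^{k}\times\BB G$, for a finite extension $G$ of $H$. If
$x\in X$ is the image of a point of $D^{k}$, then $G\ra G_{x}$ identifies $G$
with the stabilizer of a vector of $V_{x}$.
\end{lemma}
\begin{proof}
The pullback of $\OO$ along $D^{k}\ra M^{H}$ is a gerbe over a disk with
locally constant finite band, so it has a section. This section presents the
pullback of $X$ as a bundle of groups over $D^{k}$, whose fiber at a point
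with image $x$ is the preimage of $H$ in $G_{x}$. The bundle is a finite
covering of $D^{k}\times H$. By unique lifting it is a product
$D^{k}\times G$, as a bundle of groups.

Let $p\in M^{H}$ be the image of a point of $D^{k}$. It is a limit of points
$p'$ of the open cell whose isotropy group is exactly $H$. For $p'$ close to
$p$, write $p'=\exp_{p}(v)$ with $v$ small. The stabilizer of $v$ in $K_{p}$
is $K_{p}\cap K_{p'}=H$. So $G$ is the stabilizer in $G_{x}$ of
$v\in T_{p}M\subset V_{x}$.
\end{proof}

A map from a stack to $[J/L]$ is a principal $L$-bundle together with an
equivariant map to $J$. Such a map on $X^{k}$ can be specified by a map on
$X^{k-1}$, a map on each closed $k$-cell, and isomorphisms over the boundaries
of the cells. Indeed, in a chart $[Y/G]$, the part of the slice $Y$ lying in
the $k$-skeleton is obtained from the part lying in the $(k-1)$-skeleton by a
locally finite attachment along closed subspaces. The usual clutching
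construction applies there, and it is compatible with changes of chart.

\subsection{A Compact Universal Example}

Let $\UU$ be a stack with a bundle $V_{\UU}$ of rank $n$. A map
$f:X^{k}\ra\UU$, together with an isometry $f^{*}V_{\UU}\iso V$, will be
called \textit{admissible} if, for every $x$, the homomorphism
$G_{x}\ra G_{f(x)}$ extends to an injective homomorphism
$G_{x}^{*}\ra G_{f(x)}$ compatible with the actions on $V_{x}$.

\begin{proposition}\label{prop:universal}
For each $k\ge-1$ there is a compact stack $\UU_{k}=[J_{k}/L_{k}]$, with
$L_{k}=U(n)\times U(r_{k})$, which depends only on $n,m,k$ and has the
following properties.
\begin{enumerate}
\item The bundle on $\UU_{k}$ given by the standard representation of $U(n)$
satisfies the hypotheses of Theorem~\ref{thm:compact}.
\item For every $X$ as above there is an admissible map $X^{k}\ra\UU_{k}$.
\end{enumerate}
\end{proposition}
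\begin{proof}
Start with $J_{-1}=\emptyset$ and $r_{-1}=0$. Assume the statement for $k-1$,
and write $J,L,r$ for $J_{k-1},L_{k-1},r_{k-1}$. Let $(Q,\sigma)$ run through
representatives of the finitely many classes of pairs $(G^{*},\rho^{*})$.

We first construct $\UU_{k}$. For each $(Q,\sigma)$ put
\[
  R_{Q}=\{(j,\phi)\in J\times\Hom(Q,U(r))\mid
  (\sigma,\phi)\text{ embeds $Q$ in the stabilizer of $j$}\}.
\]
We claim that $R_{Q}$ is compact. Since $J$ is compact, the slice theorem
gives finitely many of its isotropy groups $H_{i}$ such that every isotropy
group is conjugate into one of them. Each $H_{i}\ra U(n)$ has finite kernel.
So the homomorphisms $Q\ra H_{i}$ that lift a conjugate of $\sigma$ have
uniformly bounded differentials, and they form a compact set. Nearby
homomorphisms of compact Lie groups are conjugate. It follows that the $\phi$
occurring in $R_{Q}$ lie in finitely many conjugacy classes. Then $R_{Q}$ is
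closed in the product of $J$ with the union of those classes, which proves the
claim.

The group $U(r)$ acts on $R_{Q}$, through $L$ on $j$ and by conjugation on
$\phi$. Let $\mathrm{St}$ be the Stiefel manifold of $r$-frames in $\C^{r+k}$,
and let $N_{Q}$ be the compact space $(R_{Q}\times\mathrm{St})/U(r)$. There is
a map
\[
  e_{Q}:N_{Q}\times\BB Q\ra[R_{Q}/U(r)]\times\BB Q\ra[J/L],
\]
whose second factor sends the object $(j,\phi)$ to $j$, and the arrow $(u,g)$
out of it to $(\sigma(g),u\phi(g))$. The map $e_{Q}$ is injective on
stabilizers, so it is the quotient by $L$ of an equivariant map $P_{Q}\ra J$
of compact spaces. It pulls the standard rank $n$ bundle back to the constant
bundle $\sigma$.

Let $CN_{Q}$ be the cone on $N_{Q}$, which is a point if $N_{Q}$ is empty. We
define $\UU_{k}$ by attaching each $CN_{Q}\times\BB Q$ to $[J/L]$ along
$e_{Q}$. More precisely, $\UU_{k}$ is glued from two open substacks. One is
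the quotient by $L$ of the open mapping cylinder of $\coprod P_{Q}\ra J$. The
other is the disjoint union over $Q$ of the open cone on $N_{Q}$ times
$\BB Q$. They overlap in $\coprod N_{Q}\times(0,1)\times\BB Q$.

This is a compact stack. The rank $n$ bundle extends over it, by $\sigma$ on
each cone, and the only new stabilizers are the groups $Q$. So
Theorem~\ref{thm:compact} applies and gives a faithful bundle, of rank $r_{k}$
say. Taking frames in both bundles gives $\UU_{k}=[J_{k}/L_{k}]$, and (1)
holds.

Now let $f:X^{k-1}\ra[J/L]$ be admissible, and let $D^{k}\times\BB G$ be a
$k$-cell of $X$. Over this cell $V$ is isomorphic to a constant bundle $\rho$.
We choose the isomorphism, and an identification $G^{*}=Q$, so that
$(G^{*},\rho^{*})$ is one of our representatives $(Q,\sigma)$. On the boundary
of the cell, $f$ consists of a $G$-equivariant bundle $E$ of rank $r$ over
$S^{k-1}$, together with a point $j(e)\in J$ for each frame $e$ of $E$. If
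$\phi_{e}:G\ra U(r)$ is the action of $G$ in the frame $e$, then
$(\rho,\phi_{e})$ fixes $j(e)$.

Let $x$ be the image of a boundary point. By Lemma~\ref{lem:cell} and
Proposition~\ref{prop:star}(3), the map $G\ra G_{x}$ extends to an injection
$G^{*}\ra G_{x}^{*}$ compatible with the actions on $V_{x}$. Since $f$ is
admissible, it follows that each $(j(e),\phi_{e})$ lies in the image of the
restriction map
\[
  R_{Q}\ra J\times\Hom(G,U(r)).
\]
This map is injective. For, the stabilizer of $j$ maps to $U(n)$ with finite
kernel, so two lifts of $\sigma$ to it agree on $Q^{0}$; and $Q$ is generated
by $Q^{0}$ and $G$. As $R_{Q}$ is compact, the restriction map is a
homeomorphism onto its image.

We thus obtain a continuous $U(r)$-equivariant map from the frame bundle of
$E$ to $R_{Q}$. There is also an equivariant map from this frame bundle to
$\mathrm{St}$, which is $2k$-connected. Together they give a map
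$h:S^{k-1}\ra N_{Q}$ such that the restriction of $f$ to the boundary is
isomorphic to the composite
\[
  S^{k-1}\times\BB G\xrightarrow{\ h\ }N_{Q}\times\BB Q
  \xrightarrow{\ e_{Q}\ }[J/L].
\]
The isomorphism respects the identifications with $V$. The cone on $h$ extends
this composite to a map $D^{k}\times\BB G\ra CN_{Q}\times\BB Q\ra\UU_{k}$. At
an interior point the induced map on stabilizers is the inclusion
$G\ra G^{*}$. Doing this for every $k$-cell gives an admissible map
$X^{k}\ra\UU_{k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gerbe}]
We have $X=X^{d}$, and an admissible map $X\ra[J_{d}/L_{d}]$ is injective on
stabilizers. So the standard representation of $L_{d}$ pulls back to a
faithful bundle of rank $n+r_{d}$.
\end{proof}

\section{Presentations}
\label{sec:pres}

We now remove the assumption that the orbifold is purely ineffective, using
the frame bundle as in \cite{HM}.

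\begin{theorem}\label{thm:main}
Given a compact Lie group $K$ and integers $d,m$, there is an integer
$r=r(K,d,m)$ with the following property. If $\OO$ is a $K$-orbifold of
dimension $d$ whose ineffective stabilizers have order at most $m$, then
$[\OO/K]$ has a smooth faithful bundle of rank $r$. Consequently
$[\OO/K]\iso[P/U(r)]$ for a smooth $U(r)$-manifold $P$.
\end{theorem}
\begin{proof}
Choose a $K$-invariant Riemannian metric on $\OO$, and let $\OO'$ be the
bundle of orthonormal tangent frames. It is a $(K\times O(d))$-orbifold of
dimension $d(d+1)/2$, with quotient $[\OO/K]$. By \cite[Prop.~5.2]{HM} it is
purely ineffective, and its stabilizers are the ineffective stabilizers of
$\OO$. Apply Theorem~\ref{thm:gerbe} and Lemma~\ref{lem:smooth}.
\end{proof}

Taking $K$ to be trivial settles the presentation problem.

\begin{cor}\label{cor:connected}
Every connected orbifold is the quotient of a smooth manifold by a locally
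free action of $U(r)$. The integer $r$ can be chosen to depend only on the
dimension and the order of the ineffective stabilizer.
\end{cor}

The question at the end of \cite{HM} is the case of the next statement in
which $\GG$ is purely ineffective with trivial finite abelian band.

\begin{cor}\label{cor:question}
Let a compact Lie group $K$ act strictly on an orbifold groupoid $\GG$ whose
ineffective stabilizers have bounded order. Then there are a smooth manifold
$P$ with an action of $K\times U(r)$, for some $r$, and a $K$-equivariant
equivalence $P\rtimes U(r)\iso\GG$.
\end{cor}
\begin{proof}
Theorem~\ref{thm:main} gives a smooth faithful bundle on $\GG\rtimes K$. This
is a bundle on $\GG_{0}$ with compatible actions of $\GG$ and $K$. Let $F$ be
its unitary frame bundle. The proper \'etale groupoid $\GG\ltimes F$ has
trivial stabilizers, so it is equivalent to its coarse quotient $P$, which is
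a manifold \cite[Cor.~4.3]{HM}. The action of $K\times U(r)$ descends to $P$.
The two projections
\[
  P\rtimes U(r)\longleftarrow(\GG\ltimes F)\rtimes U(r)\longrightarrow\GG
\]
are strictly $K$-equivariant essential equivalences, the second by
\cite[Lemma~5.1]{HM}.
\end{proof}

Proper smooth groupoids in general need not be presentable; a $U(1)$-gerbe
over $S^{3}$ with nonzero class is an example \cite[\S2]{Totaro}. We can now
say that the only obstruction is to representing their isotropy Lie algebras.

\begin{theorem}\label{thm:groupoids}
A connected proper smooth groupoid $X$ is equivalent to the quotient of a
manifold by a compact Lie group if and only if it has an almost faithful
bundle.
\end{theorem}
\begin{proof}
If $X=[P/K]$, a faithful representation of $K$ gives a faithful bundle.
Conversely, let $V$ be almost faithful of rank $n$. By Lemma~\ref{lem:smooth}
we may assume it is smooth. Its unitary frame bundle $\OO$ is a proper smooth
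groupoid with finite stabilizers, and so is equivalent to an orbifold
\cite{CM}. This orbifold is connected, because $X$ and $U(n)$ are. Hence its
ineffective stabilizers have constant order, and Theorem~\ref{thm:main}
applies to $X=[\OO/U(n)]$.
\end{proof}

Equivariant twistings of $K$-theory are classified by $H^{3}_{K}(M;\Z)$; see
\cite{AS}, \cite{TXL}. We obtain the equivariant version of Serre's theorem.

\begin{cor}\label{cor:serre}
Let a compact Lie group $K$ act smoothly on a manifold $M$. Every torsion
class $\alpha\in H^{3}_{K}(M;\Z)$ admits an equivariant $\alpha$-twisted
vector bundle of finite positive rank. Equivalently, it is the class of an
equivariant bundle of finite-dimensional complex projective spaces.
\end{cor}
\begin{proof}
If $N\alpha=0$, then $\alpha$ is the Bockstein of a class in
$H^{2}_{K}(M;\Z/N)$. That class determines a gerbe $X\ra[M/K]$ banded by the
$N$th roots of unity, and the twisted bundles are the bundles on $X$ on which
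the band acts with weight one. The pullback of $X$ to $M$ is a purely
ineffective $K$-orbifold, so $X$ has a faithful bundle $E$ of constant rank.
The weights of the band on each fiber of $E$ generate $\Z/N$. So the weight
one summand of $(E\oplus\C)^{\otimes N}$ is nonzero everywhere. Its rank is
locally constant and bounded, and we make it constant by taking suitable
multiples over open and closed substacks.
\end{proof}

\subsection{Examples}

We finish by showing that the hypotheses of Corollary~\ref{cor:connected}
cannot be dropped.

\begin{enumerate}
\item Let $p$ be prime, and let $G$ be the Heisenberg group of order
$p^{2k+1}$. Let it act on $\C^{2k}$ through a faithful diagonal action of its
quotient $(\Z/p)^{2k}$. The orbifold $[\C^{2k}/G]$ has dimension $4k$ and
ineffective stabilizer $\Z/p$. A representation of $G$ which is nontrivial on
the center has dimension at least $p^{k}$. So $r\ge p^{k}$, and the dependence
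of $r$ on both quantities is necessary. The disjoint union over all $p$, with
$k=1$, is a four-dimensional orbifold which is not presentable.

\item Consider the following connected, locally finite graph of groups. For
each $k\ge1$ there is a vertex $v_{k}$ with group $\{\pm1\}\times\Z/2^{k}$. An
edge with the same group joins $v_{k}$ to $v_{k+1}$, mapping to the latter by
$(\epsilon,b)\mapsto(\epsilon,2b)$. At $v_{k}$ there is also a loop, with
monodromy $(\epsilon,b)\mapsto((-1)^{b}\epsilon,b)$. The resulting orbispace
has a line bundle on which every stabilizer acts with kernel $\{\pm1\}$,
namely $(\epsilon,b)\mapsto\exp(2\pi ib/2^{k})$.

Given any bundle, consider the summand on which $-1$ acts by $-1$, and let
$\chi_{k}$ be its character on $\Z/2^{k}$ at $v_{k}$. The loops force
$\chi_{k}(b)=0$ for odd $b$, and the edges give $\chi_{k+1}(2b)=\chi_{k}(b)$.
So $\chi_{k}$ vanishes away from $0$. The rank of the summand is then
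divisible by every $2^{k}$, and hence is zero. Thus this orbispace has no
faithful bundle. Our results therefore fail for topological orbispaces, even
one-dimensional ones.
\end{enumerate}

Our bound on $r$ comes from repeated compactness arguments, in contrast with
the explicit bounds of \cite{BL1}, \cite{BL2} for stabilizers of bounded
order. The first example gives a lower bound which is exponential in the
dimension. This leaves the following problem.

\medskip
\textbf{QUESTION:}
For fixed $m$, is there a constant $C$ such that every connected orbifold of
dimension $d$, with ineffective stabilizer of order $m$, has a faithful bundle
of rank at most $C^{d+1}$?

\end{document}
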